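\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage{hyperref}

\title[Intersection K-theory for smooth and symplectic stacks]{Intersection K-theory for good moduli spaces of smooth and symplectic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Dnc}{\mathbb{D}^{\mathrm{nc}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\IK}{\mathrm{IK}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\HP}{\mathrm{HP}}
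\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\sst}{\mathrm{ss}}

\begin{document}

\begin{abstract}
Let $X$ be the good moduli space of a smooth stack or of a $0$-shifted symplectic stack. We construct a noncommutative motive whose periodic cyclic homology is the intersection cohomology of $X$. It depends only on $X$, and it is a summand of every noncommutative resolution of $X$. P\u{a}durariu obtained a motive with this cyclic homology for smooth symmetric stacks whose Kirwan resolution is a scheme. We also show that the motive cannot in general be replaced by a noncommutative resolution, and that extending the theorem to quasi-smooth stacks would prove the Lefschetz standard conjecture.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Intersection cohomology and noncommutative resolutions}
The intersection cohomology of a complex variety $X$ is a summand of the cohomology of each resolution of $X$ \cite{BBD}. One would like an object with the same property among noncommutative resolutions (NCRs). Its K-theory would then be an intersection K-theory of $X$.

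P\u{a}durariu \cite{P} considers the good moduli space $\pi:\X\to X$ of a smooth symmetric stack with $\dim\X=\dim X$. He constructs an NCR $\D(\X)\subset D^b(\X)$ and a summand of its noncommutative motive. He identifies the periodic cyclic homology of this summand with $\IH^\cdot(X)$ when $\pi$ is generically an isomorphism and the Kirwan resolution is a scheme. We construct a motive which needs none of the hypotheses on symmetry, dimension or stabilizers, and which also exists for an important class of singular stacks.

\subsection{Noncommutative motives for good moduli spaces}
We use two assumptions.

\textbf{A.} $\X$ is an algebraic stack of finite type over $\C$ with affine diagonal, and it has a good moduli space which is a separated scheme. Moreover $\X$ is either smooth or \emph{symplectic}, that is, the classical truncation of a $0$-shifted symplectic stack \cite{PTVV}.

\textbf{B.} Assumption A holds, the good moduli space is irreducible, and some closed point of $\X$ has finite stabilizer.
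\smallskip

We write $X$ for any irreducible component of the good moduli space, with its reduced structure. For a resolution $Y\to X$, the rational Grothendieck group $\KK_0(Y\times_XY)$ of coherent sheaves is a ring under convolution. The \emph{rank} of an element is its multiplicity along the diagonal.

\begin{thm}\label{thm1}
Let $\X$ satisfy Assumption A and let $Y\to X$ be a resolution. There is an idempotent $\varepsilon\in\KK_0(Y\times_XY)$ of rank one such that the noncommutative motive $\Dnc(X):=(D^b(Y),\varepsilon)$ has the following properties.
\begin{enumerate}
\item There are isomorphisms
\[\KK^{\mathrm{top}}_i(\Dnc(X))\cong\bigoplus_{j}\IH^{i+2j}(X,\Q),\qquad \HP_i(\Dnc(X))\cong\bigoplus_{j}\IH^{i+2j}(X,\C).\]
\item It is a direct summand of the motive of every NCR of $X$.
\item Up to isomorphism it depends only on $X$, and not on $\X$ or $Y$.
\end{enumerate}
\end{thm}

NCRs are defined in Subsection \ref{ncr}. Part (2) is a motivic form of the minimality proposed by Bondal--Orlov \cite[Section 5]{BO}. The symplectic case includes Hamiltonian reductions by arbitrary reductive groups. It also includes moduli of semistable $G$-Higgs bundles and $G$-character varieties of curves for any reductive $G$, and moduli of semistable sheaves on K3 and abelian surfaces with any Mukai vector. In general these stacks are singular, and their moduli spaces have no symplectic resolution.

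We deduce Theorem \ref{thm1} from a result on algebraic cycles. An \emph{intersection motive} is a Chow motive over $X$ which realizes to the intersection complex and satisfies a nilpotence condition, see Subsection \ref{def}.

\begin{thm}\label{thm2}
If $\X$ satisfies Assumption A, then $X$ has an intersection motive.
\end{thm}

We first show that, for any variety, having an intersection motive is an \'etale local property. This reduces the problem to linear models $V\sslash G$ and $\mu^{-1}(0)\sslash G$. In the second case we multiply $V$ by the cotangent bundle of a flag variety. The reduction of the product at a generic linearization is a symplectic orbifold with a semismall map to an affine scheme, and each component of $\mu^{-1}(0)\sslash G$ is a support of this map.

\subsection{Intersection K-theory}
Define $\IK_\cdot(X):=\KK_\cdot(\Dnc(X))$. It depends only on $X$, it is a summand of the rational K-theory of every NCR, and Theorem \ref{thm1}(1) gives a Chern character $\IK_\cdot(X)\to\IH^\cdot(X)$. It satisfies an analogue of Kirwan surjectivity \cite{Ki}.

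\begin{thm}\label{thm3}
Let $\X$ satisfy Assumption B.
\begin{enumerate}
\item If $\X$ is smooth, then $\Dnc(X)$ is a summand of the motive of every $X$-linear admissible subcategory of $D^b(\X)$ which contains $\OO_\X$.
\item If $\X=\mu^{-1}(0)/G$ for a Hamiltonian action of a reductive group on a smooth symplectic variety, then $\Dnc(X)$ is a summand of the motive of $D^b(\X)$.
\end{enumerate}
In both cases $\IK_\cdot(X)$ is a direct summand of $\KK_\cdot(\X)$.
\end{thm}

Part (1) applies to the category $\D(\X)$ of \cite{P}. Our motive can be smaller than the one defined there. For $\X=\C^2/\{\pm1\}$ there are no nontrivial attracting stacks, so the motive of \cite{P} is all of $D^b(\X)$. Its periodic cyclic homology has dimension two, whereas $\IH^\cdot(X)=\Q$.

\subsection{Limits of the construction}
One might ask for an NCR in place of a motive, or for arbitrary varieties in place of our good moduli spaces.

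\begin{thm}\label{thm4}
\begin{enumerate}
\item Every NCR $\D$ of $X=\C^2\sslash\{\pm1\}$ has $\dim\HP_0(\D)\geq2$. In particular, no NCR of $X$ satisfies Theorem \ref{thm1}(1).
\item Suppose that an idempotent of rank one satisfying Theorem \ref{thm1}(1) exists for every resolution of every affine cone over a smooth projective variety. Then the Lefschetz standard conjecture holds for all smooth complex projective varieties.
\end{enumerate}
\end{thm}

Every affine scheme is the truncation of a quasi-smooth derived scheme. So (2) already applies to any extension of Theorem \ref{thm1} to quasi-smooth symmetric stacks.

\subsection{Previous work}
The NCRs in \cite{P} globalize those of \v{S}penko--Van den Bergh \cite{SvdB}. Bu--P\u{a}durariu--Toda \cite{BPT} extend the semiorthogonal decompositions to quasi-smooth, quasi-symmetric stacks. For symmetric quivers and suitable weights, P\u{a}durariu--Toda \cite{PT} identify the topological K-theory of window categories with BPS cohomology. On the cohomological side, Kinjo \cite{Kin} proves the decomposition theorem for good moduli morphisms, and Bu--Davison--Ib\'a\~nez N\'u\~nez--Kinjo--P\u{a}durariu \cite{BDIKP} make it explicit for almost orthogonal stacks. Edidin--Satriano \cite{ES} study intersection Chow groups of GIT quotients.

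Corti--Hanamura \cite{CH} construct motivic intersection complexes of all varieties assuming conjectures on algebraic cycles. Unconditional cases include semismall maps \cite{dCM}, motives of abelian type \cite{W}, families with Tate fibres \cite{CDN}, and threefolds \cite{RV}. Our definition follows Wildeshaus \cite{W}. Proposition \ref{semismall} is essentially due to de Cataldo--Migliorini \cite{dCM}, and Proposition \ref{kunneth} is a variant of the arguments in \cite{W}, \cite{CDN}. Adding a flag to remove strictly semistable points is a classical device. Our auxiliary orbifold plays the role of Nakajima's framed quiver varieties \cite{Na}, and its semismallness is an analogue of Kaledin's theorem on symplectic resolutions \cite{Ka}.

\subsection{Future directions}
We do not construct new NCRs, and we do not describe the complement of $\IK_\cdot(X)$ in $\KK_\cdot(\X)$. We also do not prove Theorem \ref{thm3} for symplectic stacks which are not global Hamiltonian reductions.

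\section{Preliminaries}

\subsection{Conventions and notations}
Schemes are separated and of finite type over $\C$, except for geometric fibres. Varieties are integral. Chow groups, cohomology and K-theory have rational coefficients unless we say otherwise. We write $D^b(\X)$ for the bounded derived category of coherent sheaves, with its dg enhancement, and $\KK_\cdot(\X)$ for its K-theory. The complex $\IC_X$ is normalized to be perverse.

Reductive groups may be disconnected. We write $N/G$ for the quotient stack and $N\sslash G$ for the good quotient. For a cocharacter $\lambda$, we write $V^\lambda$ and $V^{\lambda>0}$ for the parts of a representation of zero and of positive weight. An \emph{orbifold} is a smooth separated Deligne--Mumford (DM) quotient stack with quasi-projective coarse space.

\subsection{Noncommutative resolutions}\label{ncr}
A category or functor is \emph{$X$-linear} if it is linear over $\mathrm{Perf}(X)$. Such functors commute with restriction to open subsets of $X$. The projection onto an $X$-linear admissible subcategory is $X$-linear. By an NCR of a variety $X$ we mean a category of one of two types.

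(I) An $X$-linear admissible subcategory $\D\subset D^b(\Y)$, where $g:\Y\to X$ is proper and $\Y$ is a smooth DM stack, which contains an object $E$ such that $Rg_*R\mathcal{H}om(E,E)$ has rank one.

(II) The category $D^b(X,\Lambda)$ of right modules over $\Lambda=\mathcal{E}nd(E)$, where $E$ is a coherent sheaf of positive rank and $\Lambda$ has locally finite global dimension.

Type (I) includes all resolutions, and the $X$-linear NCRs in the sense of \cite{P}, for which $E$ is the image of $\OO_X$. Type (II) is the notion used in \cite{SvdB}.

\subsection{Good moduli spaces}
For a symplectic representation $V$ of $G$, let $\mu:V\to\g^*$ be the quadratic moment map. The symplectic case of the next result is an equivariant formal version of the Darboux theorem of \cite{BBJ}; compare \cite[Remark 4.1.5]{Pa}.

\begin{prop}\label{local}
Let $\X$ satisfy Assumption A and let $x$ be a closed point with stabilizer $G$. If $\X$ is smooth, its good moduli space is \'etale locally isomorphic at $\pi(x)$ to $V\sslash G$, for some representation $V$. If $\X$ is symplectic, the same holds with $\mu^{-1}(0)\sslash G$, for some symplectic representation $V$.
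\end{prop}

\begin{proof}
The smooth case is \cite[Theorems 1.2 and 4.12]{AHR}. In the symplectic case, \cite[Theorem 4.2.3]{HL} shows that after an \'etale base change on the good moduli space, the derived stack is $Z/G$. Here $Z$ is the derived zero locus of an equivariant map $s:U\to\g^*$ on a smooth affine variety, and $x$ corresponds to a fixed point $u$. Self-duality of the tangent complex gives $ds(u)=0$.

Put $V=T_uU$ and choose equivariant formal coordinates $t_i$ at $u$. Let $y_a$ be Koszul generators with $\delta y_a=s_a$, and let $\xi_b$ be a basis of $\g^*$. Closed forms on $Z/G$ are computed by the Cartan model \cite{Ye}. Its completion $C$ consists of the invariant power series in $t_i,dt_i,y_a,dy_a,\xi_b$, of total degrees $0,1,-1,0,2$. The differential is $d+\partial$, where $\partial$ is the sum of $\delta$ and contraction with the infinitesimal action. The \emph{weight} of a monomial is its number of factors $dt,dy,\xi$. Thus $d$ raises weights by one and $\partial$ preserves them. The symplectic form is a cocycle $\omega$ of total degree $2$ and weights $\geq2$.

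The map $d$ preserves the order of a monomial in all the variables, and $\partial$ raises it. By the Poincar\'e lemma, the cohomology of $C$ is therefore the ring of invariant power series in $\xi$. As $\omega$ has no term of weight one, $\omega=(d+\partial)\eta$ with $\eta$ of total degree $1$. For degree reasons $\eta$ has no part of weight zero, and its part of weight one is
\[\theta=\alpha+\sum\beta_{ab}(t)\,y_a\xi_b,\]
with $\alpha$ an invariant formal $1$-form on $V$. We have $\partial\theta=0$. The weight two part of $\omega$ agrees with $d\theta$ at $t=y=0$, so $d\alpha$ is symplectic and the matrix $\beta(0)$ is invertible.

The equation $\partial\theta=0$ now says that the $s_a$ generate the same ideal as the contractions of $\alpha$ with the vector fields of $\g$. These contractions form the moment map of $d\alpha$ which vanishes at the origin. By the equivariant formal Darboux theorem we may make $d\alpha$ constant, and the moment map becomes $\mu$. Taking invariants identifies the completed local rings of the two quotients. Artin approximation \cite[Corollary 2.6]{Ar} gives a common \'etale neighbourhood.
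\end{proof}

\subsection{Chow motives over a base}
We recall the category of Chow motives over a scheme $S$ \cite[Section 2]{CH}. It is additive and idempotent complete. It is generated by objects $h(M)(r)$, where $f:M\to S$ is proper and $M$ is a smooth variety, with
\[\Hom\big(h(M)(r),h(N)(s)\big)=\CH_{\dim N+r-s}(M\times_SN).\]
Composition is convolution. The realization functor sends $h(M)(r)$ to $\rho(h(M)(r))=Rf_*\Q_M[2r]$. Morphisms between realizations are Borel--Moore classes on $M\times_SN$, and $\rho$ is the cycle class map. All of this commutes with \'etale pullback, which we denote by a subscript. Motives over a closed subscheme of $S$ form a full subcategory.

We also allow $M$ to be an orbifold, using \cite{Vi}. This adds no objects: $M$ has a finite flat cover $M'$ by a smooth scheme \cite[Theorem 1]{KV}, and $h(M)$ is a summand of $h(M')$. The decomposition theorem holds for $Rf_*\Q_M$.

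For $Z\subset S$ closed, define $\Hom_Z$ using Chow groups of the part of $M\times_SN$ over $Z$. These groups are stable under composition with morphisms on either side, and there is an exact sequence
\begin{equation}\label{loc}
\Hom_Z(A,B)\to\Hom(A,B)\to\Hom(A_{S\setminus Z},B_{S\setminus Z})\to0.
\end{equation}
In particular, morphisms extend from open subsets. The following argument is of the kind used in Rost's nilpotence lemma.

\begin{prop}\label{nil}
The ideal of $\End(A)$ formed by the morphisms which vanish on an \'etale cover of $S$ is nilpotent.
\end{prop}

\begin{proof}
Let $a$ vanish on $U\to S$ and let $c\in\Hom_Z(A,A)$. Then $ac$ pulls back to zero in $\Hom_{Z_U}(A_U,A_U)$. Over a dense open subset of $Z$ the map $Z_U\to Z$ is finite \'etale and surjective, so there pullback is injective on rational Chow groups. Hence $ac$ comes from $\Hom_{Z'}(A,A)$ with $\dim Z'<\dim Z$. Starting from $c=\mathrm{id}$, we see that any product of $\dim S+1$ such morphisms is zero.
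\end{proof}

\subsection{Noncommutative motives}\label{ncm}
As in \cite{P}, noncommutative motives are the objects of the idempotent completion of Tabuada's category $\mathbf{Hmo}_0$ with rational coefficients \cite{T}. Let $Y\to X$ be a resolution and put $R=\KK_0(Y\times_XY)$. A complex in $D^b(Y\times Y)$ supported on $Y\times_XY$ has a class in $R$, and Fourier--Mukai transforms give a ring map from $R$ to the endomorphisms of the motive of $D^b(Y)$. We use three standard facts.

(a) Let $\tau$ be the Riemann--Roch isomorphism \cite[Corollary 18.3.2]{F}. Then $\kappa\mapsto\tau(\kappa)\,p_2^*\mathrm{td}(Y)^{-1}$ is a ring isomorphism
\[R\xrightarrow{\sim}\bigoplus_k\Hom\big(h(Y),h(Y)(k)\big);\]
see \cite[Theorem 5.11.11]{CG}, whose proof applies to Chow groups. The same formula respects the composition of kernels between different resolutions.

(b) By \cite[Theorem 1.1]{Bl}, $\KK^{\mathrm{top}}(D^b(Y))$ is the topological K-theory of $Y$, and its complexification is $\HP(D^b(Y))$. This identification commutes with pullbacks and tensor products. By deformation to the normal cone and the projective bundle formula, it also commutes with projective pushforwards; compare \cite[Theorem 3.9]{HLP}. The ring $R$ is spanned by the kernels of functors $b_*a^*$, with $(a,b):Y'\to Y\times_XY$ projective and $Y'$ smooth. So, by Riemann--Roch, the Chern character intertwines the action of $R$ with the action of correspondences on $\HH^\cdot(Y)$.

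(c) An $X$-linear dg functor $\Theta:D^b(Y)\to D^b(Y)$ has a bounded coherent kernel on the derived fibre product of $Y$ with itself over $X$ \cite[Theorem 1.1.3]{BNP}. It therefore has an integral class in $R$, whose rank is the rank of $\Theta(\OO_Y)$.

\subsection{A preliminary result}\label{flag}
Let $G$ be reductive, with maximal torus $T$ and connected Borel subgroup $B\supset T$. Embed $G$ in $\mathrm{SL}_n$ and let it act by left multiplication on the space $W$ of $n\times n$ matrices. Put
\[P=G/B\times\PP(W),\qquad P^\circ=G/B\times\PP(W)^\circ,\]
where $\PP(W)^\circ=\{\det\neq0\}$. The projective scheme $P$ is homogeneous under $\Gamma=G\times\mathrm{GL}(W)$, and $G$ acts on it through $G\to\Gamma$.

\begin{prop}\label{stable}
Let $A$ be a $G$-scheme with a good quotient and let $N\subset A\times P$ be closed and $G$-stable. There is an ample linearization $\mathcal{L}$ on $P$ such that $N^{\sst}$ contains the preimage of $P^\circ$ and has finite stabilizers. Consequently $N^{\sst}/G$ is a separated DM stack, with coarse space projective over $A\sslash G$.
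\end{prop}

\begin{proof}
Let $\mathcal{T}$ be the finite set of nontrivial tori which occur as identity components of $T$-stabilizers on $N$. Choose a character $\chi$ defining an ample bundle $\mathcal{L}_\chi$ on $G/B$, such that no Weyl conjugate $w\chi$ is trivial on a member of $\mathcal{T}$. Let $\mathcal{L}=\mathcal{L}_\chi\boxtimes\OO(k)$ with $k\gg0$. Since $\PP(W)^\circ$ is stable, so is $P^\circ$ \cite[Proposition 2.18]{MFK}. Its preimage in $N$ is then semistable.

The weights of $\mathcal{L}$ at $T$-fixed points of $P$ have the form $w\chi+k\psi$, with $\psi$ in a finite set. For $k\gg0$ they are nontrivial on each $T'\in\mathcal{T}$. Every component of $P^{T'}$ contains a $T$-fixed point, so $T'$ acts nontrivially on $\mathcal{L}$ at all its fixed points. Hence no semistable point is fixed by a nontrivial torus. Closed orbits in $N^{\sst}$ have reductive stabilizers, which must then be finite. It follows that all stabilizers on $N^{\sst}$ are finite.
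\end{proof}

\section{Intersection motives}\label{im}

In this Section, $X$ is any reduced scheme of pure dimension $d$. A resolution of $X$ is a disjoint union of resolutions of its components.

\subsection{Definition and uniqueness}\label{def}
A Chow motive $I$ over $X$ is an \emph{intersection motive} if:
\begin{enumerate}
\item[(i)] $I$ restricts to $h(X^\circ)$ on some smooth dense open subset $X^\circ$;
\item[(ii)] $\rho(I)\cong\IC_X[-d]$;
\item[(iii)] for every \'etale $U\to X$, the endomorphisms of $I_U$ which vanish on a dense open subset form a nilpotent ideal.
\end{enumerate}
These conditions are preserved by \'etale pullback. Given (i), conditions (ii) and (iii) can be checked on an \'etale cover. For (ii) this follows from the support conditions which characterize $\IC_X$, and for (iii) from Proposition \ref{nil}.

\begin{prop}\label{unique}
An intersection motive $I$ is a summand of $h(Y)$ for every resolution $Y\to X$. Any two intersection motives are isomorphic.
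\end{prop}

\begin{proof}
Let $A$ be $h(Y)$ or another intersection motive. Choose inverse isomorphisms between $I$ and $A$ on a dense open subset. By \eqref{loc} they extend to $\alpha:I\to A$ and $\beta:A\to I$. By (iii), $\beta\alpha$ is invertible. If $A$ is an intersection motive, so is $\alpha\beta$.
\end{proof}

\subsection{\'Etale descent}

\begin{prop}\label{descent}
If $U\to X$ is \'etale and surjective and $U$ has an intersection motive, then so does $X$.
\end{prop}

\begin{proof}
Let $I$ be the intersection motive of $U$. Fix a resolution $Y\to X$ and put $H=h(Y)$. The smooth locus of $X$ has an intersection motive. Let $\Omega$ be a maximal dense open subset which has one. By Proposition \ref{unique}, it is the image of an idempotent $e\in\End(H_\Omega)$.

Suppose that $Z=X\setminus\Omega$ is nonempty. Remove a proper closed subset of $Z$ from $X$, so that $Z$ is irreducible and $Z_U\to Z$ is finite \'etale, of degree $n\geq1$. We will construct an intersection motive on this smaller $X$, contradicting the maximality of $\Omega$.

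Over the preimage of $\Omega$ in $U$, the image of $e$ is isomorphic to $I$. So there $e=\beta\alpha$ and $\alpha\beta=1$, for some $\alpha:H_U\to I$ and $\beta:I\to H_U$. Extend $\alpha$ and $\beta$ to $U$, and extend $e$ to $b_0\in\End(H)$. By \eqref{loc}, $(b_0)_U-\beta\alpha$ is the image of some $c\in\Hom_{Z_U}(H_U,H_U)$. Let $\bar c\in\Hom_Z(H,H)$ be $1/n$ times the pushforward of $c$. Put $b=b_0-\bar c$, which is again an extension of $e$.

In the $n$-fold fibre product of $U$ over $X$, remove the points over $Z$ which have two equal coordinates. We obtain an \'etale cover $U'\to X$ with projections $p_1,\dots,p_n:U'\to U$. Over $Z$ the $p_k$ enumerate the fibres of $Z_U\to Z$, so $\bar c_{U'}=\frac1n\sum p_k^*c$. Therefore
\[b_{U'}=\frac1n\sum_k p_k^*(\beta\alpha)=\beta'\alpha',\]
where $\alpha'=\frac1n(p_k^*\alpha)_k$ and $\beta'=(p_k^*\beta)_k$ are maps to and from $J=\bigoplus_kp_k^*I$. By Proposition \ref{unique}, $J$ is a sum of $n$ copies of an intersection motive of $U'$.

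Let $t=\alpha'\beta'\in\End(J)$. Over $\Omega$ we have $\beta'\alpha'=e$ and $\alpha'e=\alpha'$, so $t^2=t$ there. By (iii), $t^2-t$ is nilpotent. Hence so is $b_{U'}^2-b_{U'}$, and Proposition \ref{nil} gives $(b^2-b)^N=0$ for some $N\geq 1$. Choose a polynomial $\varphi(z)$ which is $0$ modulo $z^N$ and $1$ modulo $(z-1)^N$. Then $\varphi(b)$ is an idempotent extending $e$, so its image satisfies (i). Over $U'$ it factors through $J$. Its image is thus a summand of $J$ of generic rank one, and so satisfies (ii) and (iii) on $U'$. These conditions descend to $X$.
\end{proof}

\subsection{Semismall maps}

\begin{prop}\label{semismall}
Let $f:M\to S$ be proper, with $M$ an orbifold of pure dimension $m$ and $\dim M\times_SM\leq m$. Suppose that $X$ is closed in $S$, and that the fibres of $f$ over a dense open subset of $X$ are nonempty of dimension at least $(m-d)/2$. Then $X$ has an intersection motive.
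\end{prop}

\begin{proof}
The general fibres over $X$ have dimension exactly $c=(m-d)/2$, and $Rf_*\Q_M[m]$ is perverse and semisimple. On a small smooth dense open $X^\circ\subset X$, its cohomology sheaf in degree $-d$ is $R^{2c}f_*\Q$. Summands with larger support do not contribute to this sheaf. It is the permutation local system on the $c$-dimensional components of the fibres, so it contains $\Q$. Hence $\IC_X$ is a summand of $Rf_*\Q_M[m]$.

The cycle class map is bijective in top dimension. So $\End(h(M))=\End(Rf_*\Q_M)$, and this remains true after \'etale base change on $S$. Lifting a projector gives a summand $I$ of $h(M)(c)$ with $\rho(I)=\IC_X[-d]$ and $\End(I)=\End(\IC_X)$.

Over $S\setminus(X\setminus X^\circ)$, the morphisms between $h(X^\circ)$ and $h(M)(c)$ in either direction are the $(d+c)$-cycles on $f^{-1}(X^\circ)$. These also have top dimension, so the isomorphism of realizations lifts to $I\cong h(X^\circ)$ there. Extend this isomorphism and its inverse to maps between $I$ and $h(Y)$, for a resolution $Y\to X$. Their composite on $I$ is the identity, because an endomorphism of $\IC_X$ is determined generically. So $I$ is a summand of $h(Y)$, and hence a motive over $X$.

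Finally, an \'etale map $U\to X$ is Zariski locally the restriction of an \'etale map to $S$. A generically zero endomorphism of $I_U$ therefore vanishes locally, and Proposition \ref{nil} gives (iii).
\end{proof}

\subsection{Fibres with the K\"unneth property}
A quotient stack $F$ over an algebraically closed field has the \emph{K\"unneth property} if
\[\CH_\cdot(F)\otimes\CH_\cdot(F')\to\CH_\cdot(F\times F')\]
is surjective for all quotient stacks $F'$; see \cite[Section 3]{CL}. The property passes to open substacks, to stratified unions, to vector bundles, and to targets of proper representable surjections. It holds for the classifying stack of a torus.

\begin{prop}\label{kunneth}
Let $X$ be a variety and let $f:M\to X$ be proper and surjective, with $M$ a connected orbifold. Suppose that the fibres of $f$ over all algebraically closed extensions of $\C$ have the K\"unneth property. Then $X$ has an intersection motive.
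\end{prop}

\begin{proof}
Let $Z\subset X$ be closed of pure dimension. To \emph{shrink along $Z$} is to remove from $X$ a closed nowhere dense subset of $Z$. For $Z$ smooth, an \emph{Artin--Tate motive on $Z$} is a finite sum of motives $h(Z')(r)$ with $Z'\to Z$ finite \'etale. We need two observations.

First, consider a morphism in either direction between twists of $h(M)$ and of some $h(N)$, which vanishes off $Z$. After shrinking along $Z$, it factors through an Artin--Tate motive on $Z$. Indeed, by \eqref{loc} it comes from a cycle over $Z$. On the geometric generic fibres this cycle is a sum of external products. Spread them out over a finite \'etale cover $Z'\to Z$, push forward, and divide by the degree.

Second, $\Hom(h(Z')(r),h(Z'')(s))=\CH^{s-r}(Z'\times_ZZ'')$. For $r\neq s$ each such class vanishes after shrinking. For $r=s$ this is the group of maps between the corresponding permutation local systems. So, up to shrinking, morphisms of Artin--Tate motives are the graded maps between the cohomology sheaves of their realizations. These sheaves are semisimple.
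\smallskip

\emph{Step 1: the kernel $\mathfrak{n}$ of $\rho$ on $\End(h(M))$ is nilpotent.} Let $\mathfrak{n}_k\subset\mathfrak{n}$ consist of the morphisms which vanish outside a closed subset of dimension $\leq k$. Take $a,b,c\in\mathfrak{n}_k$. After removing a subset of dimension $<k$, we can write $a=vu$ and $c=v'u'$, factoring through Artin--Tate motives on a common $Z$ of dimension $k$. The morphism $ubv'$ has zero realization, so it vanishes after shrinking. Thus $abc\in\mathfrak{n}_{k-1}$, which proves the claim. The argument also applies after \'etale base change on $X$.
\smallskip

\emph{Step 2: the motive $I$.} The algebra $\End(h(M))/\mathfrak{n}$ is finite dimensional. So $h(M)$ is a finite sum of motives on which every endomorphism is nilpotent or invertible. Over a small smooth open $X^\circ$, pullback and a multisection exhibit $h(X^\circ)$ as a retract of $h(M)$. For one summand $I$, the composite $h(X^\circ)\to I_{X^\circ}\to h(X^\circ)$ is then a nonzero scalar. The opposite composite extends to an endomorphism of $I$ which is not nilpotent, hence is invertible. This proves (i).
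\smallskip

\emph{Step 3: every summand of $\rho(I)$ has support $X$.} Suppose that some summand has support $i:Z\hookrightarrow X$, with $Z\neq X$ irreducible. We shrink along $Z$ whenever needed. Let $\mathcal{E}$ be the image of
\[\mathcal{H}^\cdot(i^!Rf_*\Q_M)\to\mathcal{H}^\cdot(i^*Rf_*\Q_M).\]
This map is zero on intersection complexes whose support strictly contains $Z$. So, in any decomposition of $Rf_*\Q_M$, the sheaf $\mathcal{E}$ is the cohomology of the summands with support $Z$. In particular, the projector $e$ onto $I$ is nonzero on $\mathcal{E}$.

Choose a proper surjection $g:N\to f^{-1}(Z)$ from a smooth scheme. For $z\in Z$, the subspace $\mathcal{E}^k_z\subset\HH^k(M_z)$ has weights $\geq k$, because $i^!$ does not lower weights \cite{Sa}. The kernel of $\HH^k(M_z)\to\HH^k(N_z)$ has weights $<k$ \cite[Proposition 8.2.5]{De}. Thus $g^*$ is injective on $\mathcal{E}$. By Verdier duality, the image of the Gysin map $g_*$ on cohomology sheaves is $\mathcal{E}$.

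Both $g^*$ and $g_*$ factor through Artin--Tate motives on $Z$. We obtain $u:h(M)\to A$, injective on $\mathcal{E}$, and $v:A'\to h(M)$, with image $\mathcal{E}$ on cohomology sheaves. Hence $w=uev$ is nonzero on cohomology sheaves. By semisimplicity there is $w':A\to A'$ such that $w'w$ is a nonzero idempotent. Then $evw'ue$ is an endomorphism of $I$ which is not nilpotent and vanishes off $Z$. Extend it to the original $X$. By Step 2 the extension is invertible, which contradicts its vanishing off $Z$.
\smallskip

Condition (ii) follows from Step 3, condition (i) and the decomposition theorem. A generically zero endomorphism of $I_U$ then has zero realization, so Step 1 gives (iii).
\end{proof}

\section{Intersection motives of quotient singularities}

In this Section we prove Theorem \ref{thm2}. We use the notation of Subsection \ref{flag}.

\subsection{Local case: smooth stacks}

\begin{prop}\label{smooth}
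For every representation $V$ of $G$, the variety $V\sslash G$ has an intersection motive.
\end{prop}

\begin{proof}
Apply Proposition \ref{stable} to $N=V\times P$. The orbifold $M=N^{\sst}/G$ is connected, and it is proper and surjective over $V\sslash G$. We check the hypothesis of Proposition \ref{kunneth}.

By Luna's slice theorem \cite{Lu1}, a geometric fibre of $M$ is open in $(\mathcal{N}\times P)/H$, where $H$ is reductive and $\mathcal{N}$ is the nullcone of a representation $V'$ of $H$. Let $T_H\subset B_H$ be a maximal torus and a Borel subgroup of $H$. By the Hilbert--Mumford criterion, $\mathcal{N}$ is the union of the $H$-translates of finitely many $B_H$-stable subspaces $V'^{\lambda>0}$. The maps
\[(V'^{\lambda>0}\times P)/B_H\to(\mathcal{N}\times P)/H\]
are proper, representable and jointly surjective. Their sources are vector bundles over $P/B_H$. Replacing $B_H$ by $T_H$ does not change Chow groups, even after taking a product with another stack. Finally, the Bruhat cells stratify $P/T_H$ by vector bundles over the classifying stack of $T_H$. So the fibre has the K\"unneth property.
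\end{proof}

\subsection{Local case: symplectic stacks}
Let $V$ be a symplectic representation of $G$. Put
\[N=V\times T^*P,\qquad A=V\times\mathrm{Lie}(\Gamma)^*,\qquad S=A\sslash G.\]
The moment map of $\Gamma$ on $T^*P$ gives a projective map $q:N\to A$ and a closed embedding $N\subset A\times P$. Let $\omega$ be the symplectic form of $N$ and let $\widetilde\mu:N\to\g^*$ be the moment map of $G$. With a linearization from Proposition \ref{stable}, define
\[f:M=\widetilde\mu^{-1}(0)^{\sst}/G\longrightarrow S.\]
The map $f$ is proper. Since stabilizers are finite, $M$ is a symplectic orbifold of pure dimension
\[m=\dim V+2\dim P-2\dim G.\]
We regard $\mu^{-1}(0)\sslash G$ as a closed subscheme of $S$ through $V\times\{0\}\subset A$.

\begin{prop}\label{isotropic}
We have $\dim M\times_SM\leq m$.
\end{prop}

\begin{proof}
Let $\Sigma$ be a smooth variety and let $y,y':\Sigma\to\widetilde\mu^{-1}(0)$ have the same composite to $S$. We claim that $y^*\omega=y'^*\omega$. This shows that $M\times_SM$ is isotropic in $M\times M$ for the difference of the two symplectic forms, which gives the bound.

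We may replace $\Sigma$ by any smooth variety dominating it. Two operations leave $y^*\omega$ unchanged. The first is translation of $y$ by a map $\Sigma\to G$. Indeed, vectors tangent to orbits are $\omega$-orthogonal to $\ker d\widetilde\mu$, and along $\widetilde\mu^{-1}(0)$ they lie in this kernel. The second is replacing $y$ by $\lim_{t\to0}\lambda(t)y$, for a cocharacter $\lambda$, when the limit exists. Indeed, the forms $(\lambda(t)y)^*\omega$ do not depend on $t$.

Apply the Hilbert--Mumford criterion to $q(y)$ over the algebraic closure of $\C(\Sigma)$. After a translation, some constant cocharacter takes $q(y)$ to a closed orbit in the limit. The limit of $y$ also exists, since $q$ is proper. So we may assume that $q(y)$ and $q(y')$ have closed orbits. They lie over the same point of $S$, so after one more translation $q(y)=q(y')$.

Now $y$ and $y'$ have the same component in $V$. Let $(p,\xi)$ and $(p',\xi')$ be their components in $T^*P$. The group $\Gamma$ has finitely many orbits on $P\times P$, so we may assume that $(p,p')$ stays in one orbit. Equality of the $\Gamma$-moments says that $(\xi,-\xi')$ is conormal to this orbit. The two pullbacks of the Liouville form are therefore equal, and the claim follows.
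\end{proof}

\begin{prop}\label{relevant}
Let $x\in\mu^{-1}(0)\sslash G$ be a closed point lying on a single irreducible component, of dimension $d$. Then $f^{-1}(x)$ is nonempty and $2\dim f^{-1}(x)\geq m-d$.
\end{prop}

\begin{proof}
Let $v\in\mu^{-1}(0)$ have closed orbit and lie over $x$. Let $T_v$ be a maximal torus of its stabilizer, and let $L$ be the identity component of the centralizer of $T_v$ in $G$. Put $\ell=\dim L-\dim T_v$, which is the dimension of $Lv$. Choose a cocharacter $\lambda$ of $T_v$ with $V^\lambda=V^{T_v}$ and $\g^\lambda=\mathfrak{l}$. After conjugating, we may assume that $B$ lies in the parabolic subgroup defined by $\lambda$.

We first show that
\begin{equation}\label{dimbound}
d\geq\dim V^\lambda-2\ell.
\end{equation}
On $V^\lambda$ the map $\mu$ takes values in $(\mathfrak{l}/\mathfrak{t}_v)^*$. So the components of $\mu^{-1}(0)\cap V^\lambda$ have dimension at least $\dim V^\lambda-\ell$. By Luna \cite{Lu2}, the orbit $Lv$ is closed and the map $V^\lambda\sslash L\to V\sslash G$ is finite. Thus $v$ is stable for $L/T_v$, and near $v$ the fibres of $V^\lambda\to V\sslash G$ have dimension $\ell$. This proves \eqref{dimbound}.

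The set $\Lambda=Lv+V^{\lambda>0}$ is stable under the parabolic subgroup, hence under $B$. For $w\in\Lambda$ we have $\lim_{t\to0}\lambda(t)\mu(w)=0$. So $\mu(w)$ annihilates $\g^{\lambda\geq0}\supset\mathfrak{b}$. Let $\zeta(w)$ be the cotangent vector at the base point of $G/B$ with moment $-\mu(w)$. The assignment
\[(w,p)\mapsto\big(w,\zeta(w),(p,0)\big)\in V\times T^*(G/B)\times T^*\PP(W)\]
extends to an injective equivariant map
\[G\times^B\big(\Lambda\times\PP(W)^\circ\big)\to\widetilde\mu^{-1}(0)^{\sst}.\]
The point $(w,-\mu(w),0)\in A$ flows under $\lambda$ into $Lv\times\{0\}$, so the image lies over $x$. It follows that
\[\dim f^{-1}(x)\geq\ell+\dim V^{\lambda>0}+\dim P-\dim G.\]
Since $V$ is symplectic, $2\dim V^{\lambda>0}=\dim V-\dim V^\lambda$. Therefore
\[2\dim f^{-1}(x)\geq m-(\dim V^\lambda-2\ell)\geq m-d.\qedhere\]
\end{proof}

\subsection{Global case}

\begin{proof}[Proof of Theorem \ref{thm2}]
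By Proposition \ref{descent}, it is enough to find an intersection motive on an \'etale neighbourhood of each closed point of $X$. If $\X$ is smooth, use Propositions \ref{local} and \ref{smooth}.

Let $\X$ be symplectic and let $d=\dim X$. By Proposition \ref{local}, each point of $X$ has an \'etale neighbourhood $U$ which is a union of $d$-dimensional components of a scheme \'etale over $\mu^{-1}(0)\sslash G$. After shrinking, this scheme is the restriction of an affine scheme $S'$ \'etale over $S$. By Propositions \ref{isotropic} and \ref{relevant}, the map $M\times_SS'\to S'$ and the closed subscheme $U\subset S'$ satisfy the hypotheses of Proposition \ref{semismall}.
\end{proof}

\section{Categorification of intersection cohomology}

\subsection{The motive $\Dnc(X)$}
Let $X$ be any variety with an intersection motive $I$, and let $f:Y\to X$ be a resolution. By Proposition \ref{unique}, $I$ is the image of an idempotent $e\in\End(h(Y))$. Let $\varepsilon\in R$ correspond to $e$ under Subsection \ref{ncm}(a). It has rank one. We define $\Dnc(X)=(D^b(Y),\varepsilon)$.

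\begin{prop}\label{summand}
Let $\Phi:D^b(Y)\to\D$ and $\Psi:\D\to D^b(Y)$ be dg functors. Suppose that $\Psi\Phi$ has a bounded coherent kernel supported on $Y\times_XY$, of nonzero rank. Then $\Dnc(X)$ is a summand of the motive of $\D$.
\end{prop}

\begin{proof}
The ring $\varepsilon R\varepsilon\cong\bigoplus_k\Hom(I,I(k))$ is graded and has finitely many nonzero degrees. Its elements of rank zero form a graded ideal $J$, and $J_0$ is nilpotent by (iii). In a nonzero product of homogeneous elements of $J$, the degrees of the initial subproducts lie in a fixed finite set. If the product is long, one degree occurs many times, and so the product contains many consecutive blocks lying in $J_0$. Hence $J$ is nilpotent. It follows that $\varepsilon[\Psi\Phi]\varepsilon$ is invertible in $\varepsilon R\varepsilon$, so $[\Phi]\varepsilon$ is a split monomorphism on $\Dnc(X)$.
\end{proof}

\begin{prop}\label{functors}
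Let $\D$ be an NCR of a variety $X$ and let $f:Y\to X$ be a resolution. There are $X$-linear functors $\Phi:D^b(Y)\to\D$ and $\Psi:\D\to D^b(Y)$ such that $\Psi\Phi$ has rank one.
\end{prop}

\begin{proof}
In type (I), let $p_1,p_2$ be the projections of the classical fibre product $Y\times_X\Y$, and let $\mathrm{pr}$ be the projection onto $\D$. Put
\[\Phi(C)=\mathrm{pr}(E\otimes p_{2*}p_1^*C),\qquad\Psi(C)=p_{1*}p_2^*(E^\vee\otimes C).\]
These preserve bounded coherent complexes, since $Y$ and $\Y$ are smooth and the $p_i$ are proper. Where $f$ is an isomorphism, $\Psi\Phi(\OO_Y)$ is $Rg_*R\mathcal{H}om(E,E)$.

In type (II), let $F$ and $F'$ be the underived pullbacks to $Y$ of $E$ and $\mathcal{H}om(E,\OO_X)$. They are left and right $\Lambda$-modules respectively. Put
\[\Phi(C)=Rf_*(C\otimes^LF'),\qquad\Psi(C)=f^{-1}C\otimes^L_{f^{-1}\Lambda}F.\]
The second complex is bounded because $C$ is locally perfect over $\Lambda$. Generically $\Psi\Phi(\OO_Y)$ is $E^\vee\otimes_\Lambda E=\OO_X$.
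\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Theorem \ref{thm2} provides $I$. The image of $e$ on $\HH^\cdot(Y)$ is $\IH^\cdot(X)$ by (ii), so (1) follows from Subsection \ref{ncm}(b). Part (2) follows from Propositions \ref{summand} and \ref{functors} and Subsection \ref{ncm}(c). Part (3) follows from Proposition \ref{unique} and Subsection \ref{ncm}(a).
\end{proof}

\subsection{Comparison with the K-theory of the stack}

\begin{proof}[Proof of Theorem \ref{thm3}]
Here fibre products are taken over the possibly nonreduced good moduli space, which does not change $R$. Choose a smooth dense open $X^\circ$ over which $f$ is an isomorphism and $\X$ is DM. Let $\Phi:D^b(Y)\to D^b(\X)$ be pullback and pushforward through the classical fibre product $Y\times_X\X$. Over $X^\circ$ it is $\pi^*$.

(1) Edidin--Rydh \cite{ER} construct a smooth DM stack which maps birationally to $\X$ and is proper over $X$. Taking a finite cover by a scheme and resolving, we obtain a smooth variety $Y'$ and maps $a:Y'\to\X$ and $b:Y'\to Y$ over $X$, with $b$ proper, surjective and generically finite. Let $\mathrm{pr}$ be the projection onto the given subcategory. It fixes $\OO_\X$, so $b_*a^*\mathrm{pr}\,\Phi(\OO_Y)$ is generically $b_*\OO_{Y'}$. This has nonzero rank, and Proposition \ref{summand} applies.

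(2) Now $a^*$ need not preserve boundedness, so we pass through a smooth ambient stack. Let $V$ be the symplectic variety and let $Z=\mu^{-1}(0)$. By Proposition \ref{stable}, $\Z=(Z\times P)^{\sst}/G$ is DM and proper over $X$. The projection $q:\Z\to\X$ is smooth, and over $X^\circ$ it is a bundle with fibre $P$.

Inside $\widetilde\mu^{-1}(0)\subset V\times T^*P$, take the open set of points with finite stabilizer and remove the unstable points of $Z\times P$. Let $\mathcal{M}$ be the quotient stack. It is smooth, and the zero section gives a closed embedding $i:\Z\to\mathcal{M}$. Over $X^\circ$ the map $\mu$ is submersive along $Z$, so there $i$ is a regular embedding with normal bundle $\Omega_P$.

Choose a smooth variety $Y'$ with proper maps $a:Y'\to\Z$ and $b:Y'\to Y$ over $X$, such that $a$ is generically finite onto a component of $\Z$ dominating $X$. Put
\[\Psi=b_*(ia)^*i_*q^*:D^b(\X)\to D^b(Y).\]
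By base change, the kernel of $\Psi\Phi$ is the pushforward of the structure sheaf of the derived fibre product $(Y\times_X\Z)\times_{\mathcal{M}}Y'$. This sheaf is bounded because $\mathcal{M}$ is smooth. The classical truncation is $Y\times_XY'$, which is proper over $Y\times_XY$. So the kernel is bounded coherent and supported on $Y\times_XY$. By the self-intersection formula and Riemann--Roch, its rank is the degree of $a^*c_{\mathrm{top}}(\Omega_P)$ on a general fibre of $b$. This is a nonzero rational multiple of the topological Euler characteristic of $P$, which is positive. Proposition \ref{summand} applies again.
\end{proof}

\subsection{Cones}

\begin{proof}[Proof of Theorem \ref{thm4}]
(1) Let $Y=T^*\PP^1$, with zero section $C$. Then $Y\times_XY$ is the union of the diagonal and $C\times C$. In this paragraph K-theory is integral. We have $\KK_0(Y)=\mathbb{Z}[t]/(t^2)$ with $t=[\OO(1)]-1$, and $[\OO_C]=-2t$. Hence kernels supported on $C\times C$ act on $\KK_0(Y)$ by maps divisible by $2$. Take $\Phi$ and $\Psi$ from Proposition \ref{functors}. Modulo $2$, the functor $\Psi\Phi$ acts as multiplication by a class of rank one, so its determinant is odd. Thus it is invertible on $\HP_0(D^b(Y))=\KK_0(Y)\otimes\C$. This two-dimensional space therefore injects into $\HP_0(\D)$.

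(2) Let $Z$ be a smooth projective variety of dimension $n\geq1$, and let $L$ be the Lefschetz operator of a projective embedding. Let $X$ be the affine cone and $Y$ the blow-up of its vertex. Then $\HH^\cdot(Y)=\HH^\cdot(Z)$, and $\IH^\cdot(X)$ is the cokernel of $L$.

Let $e\in\CH_\cdot(Y\times_XY)$ correspond to the given idempotent. Away from the vertex it is an idempotent of $\CH^\cdot(Y\setminus Z)$ with constant term $1$, so it equals $1$ there. Thus $1-e$ comes from $Z\times Z$. It acts on $\HH^\cdot(Z)$ as $L\gamma$, for an algebraic correspondence $\gamma$. By hypothesis the idempotent $L\gamma$ has the same rank as $L$, so $L\gamma L=L$. We may replace $\gamma$ by its component of degree $-2$. By hard Lefschetz, $\gamma L$ is the identity on $\HH^k(Z)$ for $k<n$.

We show by induction on $n$ that the inverse of $L^{n-k}:\HH^k(Z)\to\HH^{2n-k}(Z)$ is algebraic for each $k<n$. This is the Lefschetz standard conjecture \cite[Theorem 2.9]{Kl}. For $k=n-1$ the inverse is $\gamma$. Let $k\leq n-2$, let $i:Z'\hookrightarrow Z$ be a smooth hyperplane section, and let $\theta$ be the algebraic inverse of $L^{n-1-k}$ on $\HH^k(Z')$. For $y=L^{n-k}x$ we have
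\[i_*i^*\gamma y=L\gamma y=y=i_*L^{n-1-k}i^*x.\]
By weak Lefschetz, $i_*$ is injective in this degree. So $\theta i^*\gamma y=i^*x$, and therefore $\gamma i_*\theta i^*\gamma y=\gamma Lx=x$. The correspondence $\gamma i_*\theta i^*\gamma$ is the required inverse.
\end{proof}

\end{document}
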